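\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\Var{\operatorname{Var}}
\def\eps{\varepsilon}

\begin{document}

\title{Fluctuations of directed polymers with general weights at fixed temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the directed polymer on $\Z^2$ at any fixed temperature, with any non-constant i.i.d.\ weights having an exponential moment. In every direction, we prove that the variance of the free energy and the transversal fluctuation of the path agree up to a factor $n^{o(1)}$, and that both are given by an explicit function of the limit shape. This is the scaling relation $\zeta=2\chi$, with no assumption on curvature or on the existence of exponents. The variance is always at least $n^{1/2-o(1)}$, the limit shape is $C^{1,\alpha}$ for all $\alpha<1/2$, and the KPZ exponents hold in a direction if and only if the shape has curvature exponent $2$ there.
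\end{abstract}

\section{Introduction}

Huse and Henley \cite{HH} proposed the directed polymer as a model of an interface in a medium with impurities. Let $\xi_{i,j}$, $(i,j)\in\Z^2$, be i.i.d.\ random variables and fix an \emph{inverse temperature} $\beta>0$. The \emph{partition function} is
$$Z(x,j;x',j')=\sum_{\pi:(x,j)\to(x',j')}\ \prod_{v\in\pi}e^{\beta\xi_v},\qquad Z_{m,n}=Z(0,1;m,n),$$
where the sum runs over up-right paths. The \emph{free energy} is $\log Z_{m,n}$, and the \emph{polymer measure} $Q_{m,n}$ gives each path a probability proportional to its weight.

When $m$ and $n$ are comparable, the free energy should fluctuate by $n^{\chi}$ and the path by $n^{\zeta}$, with $\chi=1/3$ and $\zeta=2/3$, and the limit law should be Tracy--Widom GUE. This is known for the log-gamma polymer \cite{Sep,BCR,BCD}. For general weights, Krishnan and Quastel \cite{KQ} and Ransford \cite{Ran} obtained the Tracy--Widom law in part of the intermediate disorder regime of \cite{AKQ}, where $\beta=n^{-\alpha}$. Ransford's theorem covers all weights with an exponential moment when $1/5<\alpha<1/4$.

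For fixed $\beta$ and general weights the known bounds are far apart. The fluctuations are at least of order $\sqrt{\log n}$ \cite{Piza,BC} and, for a wide class of laws, at most of order $\sqrt{n/\log n}$ \cite{AZ}. The conjectured exponents solve the two relations
$$\chi=2\zeta-1,\qquad \zeta=2\chi .$$
The first reflects the curvature of the limit shape, and has been proved under unverified hypotheses \cite{NP,Cha,AD}. The second is special to the plane. It says that the free energy, as a function of the endpoint, is as rough as a random walk. It is usually derived from a stationary version of the model with independent increments \cite{BCS,Sep,KSZ}. Negative correlation has been proposed as a substitute for independence; see \cite{BS}.

According to \cite{KSZ}, preliminary preprints of Armstrong and of Bou-Rabee, Yang and Zhang from December 2026 report convergence to the directed landscape for planar first- and last-passage percolation, under model-specific assumptions on the weights. We know these works only through that description and do not use them.

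In this paper we prove $\zeta=2\chi$ for the polymer at every temperature and in every direction. The weights may be Gaussian, Bernoulli, or have any other non-degenerate law with an exponential moment. We also prove a form of the first relation that holds whatever the limit shape is. We do not prove that the shape is quadratic, so we obtain neither the value $\chi=1/3$ in a prescribed direction nor the Tracy--Widom law. We show that this property of the shape is the only obstacle to the exponents.

\section{Main results}

Throughout, $\beta>0$ is fixed, $\xi_{0,0}$ is not constant, and $\E e^{c|\xi_{0,0}|}<\infty$ for some $c>0$. Adding a constant to the weights changes nothing of substance, so we take $\E\xi_{0,0}=0$ and write $\omega_{i,j}=\beta\xi_{i,j}$. The \emph{limit shape} is the concave function
$$\Lambda(s)=\lim_{n\to\infty}\frac1n\E\log Z_{\lfloor sn\rfloor,n},\qquad s\ge0 .$$
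For $s>0$ define
$$\Phi_s(u)=2\Lambda(s)-\Lambda(s+u)-\Lambda(s-u),\qquad
\ell_n(s)=\sup\Big\{0<k\le \frac{sn}2:\ n\Phi_s(k/n)\le\sqrt k\Big\}.$$
Thus $\ell_n(s)$ is the distance at which the bending of the shape matches the fluctuation of a random walk.

For a path from $(0,1)$ to $(m,n)$, let $X_j$ be the column where it steps from row $j$ to row $j+1$, with $X_0=0$ and $X_n=m$. Its \emph{transversal fluctuation} is $D=\max_j|X_j-sj|$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(n^{-A})$ for every $A$.

\begin{theo}\label{main}
Let $s$ lie in a compact subset of $(0,\infty)$, let $|m-sn|\le1$, and put $\ell=\ell_n(s)$. Uniformly in $s$ and $m$,
$$\Var(\log Z_{m,n})=\ell\,n^{o(1)},\qquad \E\int D\,dQ_{m,n}=\ell\,n^{o(1)},\qquad \ell\ge n^{1/2-o(1)}.$$
Moreover, for each small $\eps>0$, with overwhelming probability
$$|\log Z_{m,n}-n\Lambda(s)|\le n^{\eps}\sqrt\ell\qquad\text{and}\qquad Q_{m,n}(D>n^{\eps}\ell)\le e^{-\sqrt\ell}.$$
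\end{theo}

In particular $\chi\ge1/4$ and $\zeta\ge1/2$ in every direction, including the diagonal.

\begin{cor}\label{cor}
\begin{enumerate}
\item Fix $s>0$ and $1<\kappa<\infty$. Then $\Phi_s(u)=u^{\kappa+o(1)}$ as $u\to0$ if and only if
$$\Var(\log Z_{\lfloor sn\rfloor,n})=n^{2\chi+o(1)},\qquad \chi=\frac{\kappa-1}{2\kappa-1}.$$
In that case the mean transversal fluctuation is $n^{2\chi+o(1)}$. So the statements $\kappa=2$, $\chi=1/3$ and $\zeta=2/3$ are equivalent.
\item The function $\Lambda$ is differentiable on $(0,\infty)$, and $\Lambda'$ is locally H\"older continuous of every order $\alpha<1/2$.
\end{enumerate}
\end{cor}

Differentiability of the shape in last-passage percolation was recently proved by Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS}, following \cite{OAI}.

Theorem \ref{main} rests on a result about polymers that start from a whole row. Fix a \emph{tilt} $\theta>0$. For $j\ge1$ let $w_{i,j}=e^{\omega_{i,j}}$. In row $0$ we use one of two boundary conditions:
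$$w_{i,0}=e^{\theta}\quad(\emph{flat}),\qquad w_{i,0}=e^{\theta+\omega_{i,0}}\quad(\emph{random}).$$
Define $W_0$ by $W_0(0)=1$ and $W_0(i)=w_{i,0}W_0(i-1)$. For $j\ge1$ set
$$W_j(x)=\sum_{y\le x}W_0(y)Z(y,1;x,j).$$
We write $H_j=\log W_j$, or $H^\theta_j$ when the tilt matters.

\begin{theo}\label{incr}
Let $\theta$ lie in a compact subset of $(0,\infty)$, let $0\le N\le n$, and put $S_k=H_N(k)-H_N(0)-\theta k$.
\begin{enumerate}
\item For either boundary condition and every convex $\psi$, $\E\psi(S_k)$ is non-decreasing in $k\ge0$.
\item For either boundary condition and every $\eps>0$, w.o.p.\ $|S_k|\le n^\eps\sqrt k$ for all $0\le k\le n^2$.
\item For the random boundary condition, $\Var S_k\ge ck$ for all $k\ge0$, where $c>0$ depends only on the law of $\omega_{0,0}$.
\end{enumerate}
\end{theo}

\begin{remark}
We do not claim that the increments of $H_N$ are independent or negatively correlated. All three parts come from one exact identity, Proposition \ref{identity}.
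\end{remark}

\section{Ideas behind the proof}

To compare $S_{k+1}$ with $S_k$ we must translate the profile $W_N$ by one site. We do this one coordinate at a time, and so obtain a path in the space of profiles. The difference $\psi(S_k)-\psi(S_{k+1})$ is a line integral along this path.

There is such a path in each row. As in the Lindeberg method of \cite{KQ,Ran}, we compare consecutive rows through a sequence of local changes. Here each change exchanges two neighbouring weights. They have the same law, so the error has mean zero exactly and no Taylor expansion is needed. This is why $\beta$ need not be small.

What remains is an integral around one triangle for each lattice site. By Green's theorem it is the integral of $\psi''$ against a Jacobian, and the Jacobian is non-negative because crossing paths must meet. Roughly, the triangle at a site contributes only if the polymers ending at $(0,N)$ and $(k,N)$ separate there. They separate once, so the total is of order one and the variance grows linearly in $k$. For the solvable O'Connell--Yor polymer, a link between free energy correlations and coalescence is developed in \cite{RSZZ}.

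The passage to Theorem \ref{main} uses familiar tools. If the polymer stays in a tube of width $L$, then free energies at distance $3L$ are nearly independent, as in \cite{Cha,AD}. By Theorem \ref{incr} they differ by about $\sqrt L$, so each fluctuates by at most that much. This in turn narrows the tube, as in \cite{NP}, and we iterate. Point-to-point increments are then trapped between those of two tilted profiles, as in \cite{BCS,Sep}.

Section \ref{basic} collects preliminary estimates. Section \ref{exch} proves the identity, and Section \ref{pfincr} deduces Theorem \ref{incr}. Sections \ref{loc} and \ref{pfmain} prove Theorem \ref{main}.

\section{Local estimates for the polymer}\label{basic}

We write $X\prec Y$ if $X\le n^\eps Y$ w.o.p.\ for every $\eps>0$, and $X=O_\prec(Y)$ if $|X|\prec Y$. This notation is borrowed from random matrix theory. All such bounds are uniform in the parameters, so polynomially many translates of them hold simultaneously. Tilts always lie in a fixed compact subset of $(0,\infty)$. The free energies we use have moments bounded by powers of $n$, as one sees by applying the next two lemmas with larger $n$. Hence the complement of an event of overwhelming probability can be ignored in expectations.

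Exchanging the tails of two crossing paths gives, for $y\le y'$ and $x\le x'$,
\begin{equation}\label{cross}
Z(y,j;x,j')\,Z(y',j;x',j')\ge Z(y',j;x,j')\,Z(y,j;x',j').
\end{equation}

\begin{lem}\label{crude}
Let $f(k,r)=\E\log Z_{k,r}$.
\begin{enumerate}
\item $f$ is superadditive and concave in $k$, and $f(0,r)=0$.
\item $0\le f(k,r)\le C\big((k+r)\log\binom{k+r}{k}\big)^{1/2}\le C\sqrt{kr\log(k+r)}$. If $r\ge2k$ then $f(k,r)\ge c\sqrt{kr}$.
\item For each $\eps>0$, w.o.p.\ $|\log Z_{k,r}-f(k,r)|\le(n+k)^\eps\sqrt{k+r}$ for all $k\ge0$ and $r\le n$.
\end{enumerate}
\end{lem}

\begin{proof}
Superadditivity follows by concatenating paths, and concavity by taking logarithms and expectations in \eqref{cross}.

Let $M\le\binom{k+r}k$ be the number of paths. For small $\lambda>0$, the expected maximum of the path sums of $\omega$ is at most $\lambda^{-1}\log M+C\lambda(k+r)$. Take $\lambda=c\sqrt{\log M/(k+r)}$ and add $\log M$ to get the upper bound. Keeping only the two extreme paths shows $f(1,r)\ge c\sqrt r$ for $r\ge2$. Superadditivity then gives the lower bound.

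For part 3, truncate the weights at $(n+k)^{\eps/2}$. Each antidiagonal then affects $\log Z_{k,r}$ by at most $2(n+k)^{\eps/2}$, and Azuma's inequality applies.
\end{proof}

It follows that $f(k,r)\le r\Lambda(k/r)$ and that $\Lambda(s)=o(s)$ as $s\to\infty$. By reflection, $\Lambda(s)=s\Lambda(1/s)\ge c\sqrt s$ for $s\ge2$. So $\Lambda$ is strictly increasing, and
$$\gamma(\theta)=\max_{s\ge0}\,(\Lambda(s)-\theta s)$$
is a finite convex function of $\theta>0$. The maximizers are called the \emph{directions of $\theta$}. They are the negatives of the slopes of $\gamma$ at $\theta$, so they are locally bounded and decrease with $\theta$.

\begin{lem}\label{line}
Let $j,j'\le n$.
\begin{enumerate}
\item For either boundary condition, $H_j(x)=H_0(x)+j\gamma(\theta)+O_\prec(\sqrt j)$. W.o.p., the terms with $y<x-n^2$ make up a fraction at most $e^{-n^{3/2}}$ of $W_j(x)$.
\item For the flat boundary condition put $h_j(x)=H_j(x)-\theta x$, and let $h'$ be the same object started from row $j$. Then w.o.p.
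$$\min_{|y-x|\le n^2}h_j(y)-1\le h_{j+j'}(x)-h'_{j'}(x)\le\max_{|y-x|\le n^2}h_j(y)+1 .$$
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{crude}, w.o.p.\ the logarithm of the term $y=x-k$ in $W_j(x)/W_0(x)$ is
$$f(k,j)-\theta k+O\big((n+k)^\eps\sqrt{k+j}\big)\qquad\text{for all }k .$$
This is below $-\theta k/2$ once $k\ge n^{3\eps}j$. We obtain the claim about distant terms, and also $H_j(x)=H_0(x)+\mu_j+O_\prec(\sqrt j)$ with $\mu_j=\max_k(f(k,j)-\theta k)$.

Decompose the paths according to where they leave row $j$. The sums defining $h_{j+j'}(x)$ and $h'_{j'}(x)$ then differ only by the factors $e^{h_j(y)}$. Distant terms are negligible in both, which proves part 2.

Taking $j=j'=n$ now gives $|\mu_{2j}-2\mu_j|\le C_\eps j^{1/2+\eps}$. Since $\mu_j/j\to\gamma(\theta)$, summing over dyadic scales gives $|\mu_j-j\gamma(\theta)|\le C_\eps j^{1/2+\eps}$.
\end{proof}

Let $I_j(x)=H_j(x+1)-H_j(x)$. Since $H_j-H_0$ is stationary and integrable, $\E I_j(x)=\theta$. These increments are unbounded even if the weights are bounded, because a path can be nearly vertical for a long time. The next lemma shows that this is rare.

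\begin{lem}\label{tail}
For either boundary condition, $|I_j(x)|\prec1$ for $j\le n$.
\end{lem}

\begin{proof}
The lower bound follows from $I_j(x)\ge\log w_{x+1,j}$. For the upper bound, let $\mathcal P(a)$ be the statement
$$H_j(r)-H_j(0)\prec r+n^a\qquad(0\le r,j\le n).$$
Lemma \ref{line} gives $\mathcal P(1/2)$. It suffices to show that $\mathcal P(a)$ implies $\mathcal P(a/2)$.

Fix $\eps$ much smaller than $a$. Let $M$, $k_1$, $k_0$ be the integer parts of $n^{a+3\eps}$, $n^a$, $n^{a-2\eps}$. If $j\le M$, Lemma \ref{line} already gives the bound $r+\sqrt M$. So let $j>M$, and first let $r\le k_0$. Write
$$W_j(r)=\sum_{k\ge0}W_{j-M}(r-k)\,Z(r-k,j-M+1;r,j).$$
Compare a term with $k\le2k_0$ to the term $k=k_1$. By $\mathcal P(a)$, its first factor is larger by at most $\exp(Cn^{a+\eps})$. By Lemma \ref{crude}, its second factor is at most $\exp(Cn^{a+\eps})$, while the second factor for $k=k_1$ is at least $\exp(cn^{a+3\eps/2})$. Hence w.o.p.\ the terms with $k>2k_0$ carry at least half of the sum.

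These terms have $r-k\le-k_0$, so \eqref{cross} gives
$$\frac{W_j(r)}{W_j(0)}\le2\,\frac{Z(-k_0,j-M+1;r,j)}{Z(-k_0,j-M+1;0,j)} .$$
By concavity, $f(k_0+r,M)-f(k_0,M)\le rf(k_0,M)/k_0\le Cn^{3\eps}r$. Therefore $H_j(r)-H_j(0)\prec n^{3\eps}(r+n^{a/2})$. For $r>k_0$, add this bound over blocks of length $k_0\ge n^{a/2}$. Since $\eps$ was arbitrary, $\mathcal P(a/2)$ follows.
\end{proof}

\section{The exchange identity}\label{exch}

Fix a boundary condition, integers $N\ge0$ and $k\ge1$, and a real number $v$. With $W_{-1}=0$, every row $j\ge0$ satisfies
$$W_j(i)=w_{i,j}\big(W_{j-1}(i)+W_j(i-1)\big).$$
The shifted profile $\widehat W_j(i)=e^{v-\theta}W_j(i+1)$ satisfies the same recursion with $w_{i+1,j}$ in place of $w_{i,j}$.

For $0\le j\le N$, $y\in\Z$ and $U,R>0$, define a profile $\eta=\eta_j^y(U,R)$ on row $j$ by
\begin{align*}
\eta(i)&=W_j(i)\quad(i<y),\qquad \eta(y)=R,\qquad \eta(y+1)=w_{y+2,j}\big(\widehat W_{j-1}(y+1)+U\big),\\
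\eta(i)&=w_{i+1,j}\big(\widehat W_{j-1}(i)+\eta(i-1)\big)\quad(i>y+1).
\end{align*}
So the site $y$ sends $R$ to the next row and $U$ to its right neighbour. Put
$$a=\widehat W_j(y),\qquad b=W_j(y).$$
When $U=a$, the profile equals $\widehat W_j$ to the right of $y$.

Everything below is unchanged if all profiles are multiplied by a common factor. When $j=0$ we may therefore normalize by $W_0(y-1)=1$. With this convention, \emph{the map $(U,R)\mapsto\eta_j^y(U,R)$ does not involve $w_{y,j}$ or $w_{y+1,j}$.}

A profile $\eta$ on row $j$ produces the values
$$Y_x=\sum_i\eta(i)Z(i,j+1;x,N)$$
on row $N$, where $Y_x=\eta(x)$ if $j=N$. For $\eta=\eta_j^y(U,R)$ we have $Y_x=c_x+p_xU+q_xR$ with non-negative coefficients. Here $q_x=Z(y,j+1;x,N)$, and $p_x$ is a positive combination of the $Z(i,j+1;x,N)$ with $i>y$. Hence by \eqref{cross},
$$J(U,R):=\frac{q_0p_k-p_0q_k}{Y_0Y_k}\ge0 .$$
Let $S=\log(Y_k/Y_0)-\theta k$. Let $\Delta(a,b)$ be the triangle in the $(U,R)$ plane with vertices $(a,a)$, $(a,b)$, $(b,b)$, and set
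$$A_j^y=\iint_{\Delta(a,b)}\psi''(S)\,J\,dU\,dR .$$

\begin{prop}\label{identity}
If $\psi$ is convex and $\psi''$ is bounded and continuous, then
\begin{equation}\label{id}
\E\psi(S_{k+1}+v)-\E\psi(S_k)-v\,\E\psi'(S_k)=\sum_{j=0}^N\sum_{y\le k}\E A_j^y .
\end{equation}
\end{prop}

\begin{proof}
By truncating $\psi''$ and passing to the limit, we may assume that $\psi'$ is bounded. We integrate the one-form
$$\varphi=\psi'(S)\,d\log Y_k$$
along curves in the family $\eta_j^y$. Let $\sigma_j^y$ be its integral from $(a,a)$ to $(a,b)$, and $\tau_j^y$ its integral from $(a,b)$ to $(b,b)$. Let $[t,t']$ be its integral along the diagonal from $(t,t)$ to $(t',t')$. Set $\sigma_{-1}^y=0$. Along each segment $\log Y_k$ is monotone and changes by no more than the logarithm of the moving parameter does. So all the integrals used below have finite expectation.

We have $d\varphi=\psi''(S)J\,dU\wedge dR$. The vertices $(a,a),(a,b),(b,b)$ are in clockwise order both when $a<b$ and when $a>b$. By Green's theorem,
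\begin{equation}\label{green}
\sigma_j^y+\tau_j^y-[a,b]=-A_j^y .
\end{equation}
Define
$$R_0=w_{y,j}\big(\widehat W_{j-1}(y)+W_j(y-1)\big),\qquad R_1=w_{y+1,j}\big(\widehat W_{j-1}(y)+W_j(y-1)\big),$$
and split $[a,b]=[a,R_1]+[R_1,R_0]+[R_0,b]$. We identify the three pieces.

First, $\eta_j^{y-1}(U,W_j(y-1))=\eta_j^y(t,t)$ with $t=w_{y+1,j}(\widehat W_{j-1}(y)+U)$. As $U$ goes from $\widehat W_j(y-1)$ to $W_j(y-1)$, $t$ goes from $a$ to $R_1$. Thus $[a,R_1]=\tau_j^{y-1}$.

Second, exchanging $w_{y,j}$ and $w_{y+1,j}$ exchanges $R_0$ and $R_1$ and leaves the diagonal curve fixed. Thus $\E[R_1,R_0]=0$.

Third, for $j\ge1$ the segment defining $\sigma_{j-1}^y$ consists of the profiles that equal $W_{j-1}$ to the left of $y$ and $\widehat W_{j-1}$ to the right, with the value at $y$ going from $\widehat W_{j-1}(y)$ to $W_{j-1}(y)$. Pass these profiles through a row that has weight $w_{i,j}$ at $i\le y$ and weight $w_{i+1,j}$ at $i>y$. The image is the diagonal segment from $R_0$ to $b$. This modified row has the law of row $j$ and is independent of the other rows. Thus $\E[R_0,b]=\E\sigma_{j-1}^y$. The same holds for $j=0$, where $R_0=b$.

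Substituting in \eqref{green},
\begin{equation}\label{local}
\E\sigma_j^y-\E\sigma_{j-1}^y+\E\tau_j^y-\E\tau_j^{y-1}=-\E A_j^y .
\end{equation}
Now $\tau_j^k=0$. Also $\sigma_N^y=0$ for $y\ne k$, while $\sigma_N^k=\psi(S_k)-\psi(S_{k+1}+v)$. Summing \eqref{local} gives
\begin{equation}\label{summed}
\sum_{j=0}^N\sum_{-M<y\le k}\E A_j^y=\E\psi(S_{k+1}+v)-\E\psi(S_k)+\sum_{j=0}^N\E\tau_j^{-M}.
\end{equation}

It remains to find the limit of $\E\tau_j^y$ as $y\to-\infty$. For this we return to the normalization $W_0(0)=1$. We have $|\tau_j^y|\le C|\log(a/b)|$, and the law of $a/b$ does not depend on $y$. So the $\tau_j^y$ are uniformly integrable. Let $\widehat Y_x\in(0,\infty)$ be the value produced by the profile $\widehat W_j$.

If $j\ge1$, then $\widehat Y_k$ is a convergent sum over paths. The quantity $p_ka$ is part of the contribution of the paths that enter row $j$ at or to the left of $y$, and $c_k$ includes all the other paths. Hence $p_ka/c_k\to0$, and $\E\tau_j^y\to0$.

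If $j=0$, then $p_xa\to\widehat Y_x$ and $c_x+q_xb\to0$. Hence
$$\tau_0^y-\psi'\big(\log(p_k/p_0)-\theta k\big)\log(b/a)\to0\quad\text{in }L^1 .$$
Here $\log(b/a)=\theta-v-\log w_{y+1,0}$ has mean $-v$ and is independent of $p_0$ and $p_k$. Moreover $\log(p_k/p_0)-\theta k$ converges to $\log(\widehat Y_k/\widehat Y_0)-\theta k$, which has the law of $S_k$. So $\E\tau_0^y\to-v\E\psi'(S_k)$, and \eqref{id} follows from \eqref{summed}.
\end{proof}

The same computation bounds the total mass of the Jacobians when there is no shift.

\begin{lem}\label{count}
Let $K>0$. Carry out the construction above with $\widehat W_j=e^{-2K}W_j$, using the weight $w_{i,j}$ in place of $w_{i+1,j}$ at each $i>y$. Then $|S-S_k|\le2K$ on every triangle, and almost surely
$$\sum_{j,y}\iint_{\Delta(e^{-2K}b,\,b)}J\,dU\,dR\le6K^2 .$$
\end{lem}

\begin{proof}
On each triangle $e^{-2K}W_j\le\eta\le W_j$. So $e^{-2K}W_N(x)\le Y_x\le W_N(x)$, which gives the first claim.

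Now $R_0=R_1$ and no row is modified, so \eqref{local} holds without expectations. Use it with $\psi(t)=(t-S_k)^2/2$. Then $\sigma_N^k=-2K^2$ and $|\tau_0^y|\le4K^2$. As before, $\tau_j^y\to0$ as $y\to-\infty$ for $j\ge1$. Summing proves the second claim.
\end{proof}

\section{Proof of Theorem \ref{incr}}\label{pfincr}

\emph{Part 1.} For $k\ge1$, take $v=0$ in \eqref{id} and approximate a general convex $\psi$. The step from $k=0$ to $k=1$ is Jensen's inequality.

\medskip
\emph{Part 3.} Take $\psi(t)=t^2/2$ and let $\mathcal A(v)$ be the right side of \eqref{id}. Since $\E S_k=0$,
$$\mathcal A(v)=\tfrac12(\Var S_{k+1}-\Var S_k)+\tfrac12v^2 .$$
In particular $\mathcal A(1)=\mathcal A(0)+1/2\ge1/2$. We show that $\mathcal A(1)\le C\mathcal A(0)$, term by term.

Fix $(j,y)$ and condition on all weights except $w_{y+1,j}$. This fixes $b$ and the function $J$. Let $t$ be the value of $\log(a/b)$ when $v=0$. It equals $\omega_{y+1,j}$ plus a constant. For $j=0$ this is where the random boundary condition is used. Let
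$$g(t)=\iint_{\Delta(be^t,b)}J\,dU\,dR,$$
with $J$ taken at $v=0$. Increasing $v$ increases $Y_0$ and $Y_k$ and does not change $p_x,q_x$. So $A_j^y=g(t)$ when $v=0$, and $A_j^y\le g(t+1)$ when $v=1$.

The function $URJ(U,R)$ changes by a factor at most $e^{|u|}$ when $U$ or $R$ is multiplied by $e^u$. In logarithmic coordinates centred at $(b,b)$, the triangle is a fixed triangle dilated by $t$. Therefore $g(t)=t^2\bar g(t)$, where $\bar g(t')\le e^{2|t-t'|}\bar g(t)$. Also $g$ increases as $t$ moves away from $0$. These facts give
$$g(t+1)\le C\big(g(t)+\bar g(0)\big),\qquad g(t)\ge e^{-2}\min(t^2,1)\,\bar g(0).$$
Since the weights are not constant, $\inf_x\E\min((\omega_{0,0}-x)^2,1)>0$. Averaging over $w_{y+1,j}$ gives $\E g(t+1)\le C\E g(t)$.

Thus $\Var S_{k+1}-\Var S_k\ge c$ for $k\ge1$. Finally $\Var S_1\ge\Var\omega_{1,N}$, because $S_1-\omega_{1,N}$ is independent of $\omega_{1,N}$.

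\medskip
\emph{Part 2.} Fix a small $\eps$, a large $A$, and $1\le k_*\le n^2$. Put
$$K=n^\eps,\qquad v=-K,\qquad \lambda=\frac1{2K\sqrt{k_*}} .$$
Let $\psi$ solve $\psi''=\lambda^2\min(\psi,n^A)$ with $\psi(0)=1$ and $\psi'(0)=0$. Then $\psi(t)=\cosh\lambda t$ until it reaches $n^A$. Everywhere $|\psi'|\le\lambda\psi$, and so $\psi(t+u)\le e^{\lambda|u|}\psi(t)$. We bound the right side of \eqref{id} for $1\le k<k_*$.

Write $t=\log(a/b)=I_j(y)-\theta-K$. Since $URJ\le q_0R/Y_0\le1$, we always have
\begin{equation}\label{trivial}
A_j^y\le n^At^2\sup_{\Delta(a,b)}\frac{q_0R}{Y_0}\le n^At^2 .
\end{equation}

Suppose first that $y\le-n^2$. If $j=N$ then $q_0=0$. Otherwise, on the triangle we have $R\le e^{|t|}a$ and $\eta(0)\ge e^{-|t|}\widehat W_j(0)$. Hence
$$\frac{q_0R}{Y_0}\le e^{2|t|}\,\frac{\widehat W_j(y)\,Z(y,j+1;0,N)}{\widehat W_j(0)\,Z(0,j+1;0,N)} .$$
Apply Lemmas \ref{crude} and \ref{line} with $|y|$ in place of $n$. The right side is at most $e^{-\theta|y|/2}$, outside an event of probability smaller than any power of $1/|y|$. So these terms contribute $O(n^{-3})$ in total.

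Now let $-n^2<y\le k$. By Lemma \ref{tail} and \eqref{trivial}, at a total cost $O(n^{-3})$ we may assume that $|I_j(y)-\theta|\le K$ and, if $j\ge1$, that $|I_{j-1}(i)-\theta|\le K$ for $y<i\le k$. Then
$$e^{-2K}b\le a\le b,\qquad e^{-2K}W_{j-1}\le\widehat W_{j-1}\le W_{j-1}\ \text{ on }(y,k].$$
Define $Y^\circ,S^\circ,J^\circ$ by replacing $\widehat W_{j-1}$ with $e^{-2K}W_{j-1}$ in $\eta_j^y$. This leaves $p_x,q_x$ unchanged, and $Y_x^\circ\le Y_x\le e^{2K}Y_x^\circ$ for $x\in\{0,k\}$. So $J\le J^\circ$ and $|S-S^\circ|\le2K$, which gives
$$A_j^y\le\lambda^2e^{2K\lambda}\iint_{\Delta(e^{-2K}b,\,b)}\psi(S^\circ)\,J^\circ\,dU\,dR .$$
The right side does not involve $w_{y+1,j}$. Its expectation is therefore unchanged if we replace $w_{i+1,j}$ by $w_{i,j}$ for all $i>y$. After this replacement it is an integral over one of the triangles of Lemma \ref{count}. That lemma yields
$$\sum_{j,y}\E A_j^y\le6K^2\lambda^2e^{4K\lambda}\,\E\psi(S_k)+O(n^{-3})\le\frac C{k_*}\E\psi(S_k).$$

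Put $\tilde\psi=\psi+v\psi'$, so that $\psi/2\le\tilde\psi\le3\psi/2$. By convexity $\psi(S_{k+1}+v)\ge\tilde\psi(S_{k+1})$. Hence \eqref{id} gives
$$\E\tilde\psi(S_{k+1})\le(1+C/k_*)\,\E\tilde\psi(S_k).$$
Lemma \ref{tail} gives $\E\psi(S_1)\le C$, so $\E\psi(S_{k_*})\le C$. By Markov's inequality,
$$\P\big(|S_{k_*}|\ge2K\sqrt{k_*}\log(2n^A)\big)\le Cn^{-A}.$$
A union bound over $k_*$ completes the proof. \qed

\section{Localization of tilted polymers}\label{loc}

Let $Q^\theta$ be the polymer measure associated with $W_n(x)$. Given a direction $s$, write $D=\max_{0\le j\le n}|X_j-x+s(n-j)|$, where $X_0$ is now the column at which the path leaves row $0$, and $X_n=x$.

\begin{prop}\label{tube}
Let $0<\delta\le1$ and $\delta^{-2}\le L\le Cn$. Suppose that all directions of all tilts in $[\theta-\delta,\theta+\delta]$ are within $L/n$ of $s$.
\begin{enumerate}
\item For the flat boundary condition, $H_j^\theta(0)=j\gamma(\theta)+O_\prec(\sqrt L)$ for $j\le n$.
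\item For either boundary condition and each small $\eps>0$, w.o.p.
$$Q^\theta\big(D>L+n^\eps\sqrt L/\delta\big)\le\exp(-n^{\eps/2}\sqrt L).$$
\end{enumerate}
\end{prop}

\begin{proof}
We start with the flat boundary condition. Let $B_i=n^{2^{-i}}\sqrt L$ and $\delta_i=\delta(\frac12+2^{-i})$. We prove by induction on $i\ge1$ that
\begin{equation}\label{ind}
H_j^{\theta'}(0)=j\gamma(\theta')+O_\prec(B_i)\qquad\text{for }j\le n,\ |\theta'-\theta|\le\delta_i .
\end{equation}
The case $i=1$ is Lemma \ref{line}.

Assume \eqref{ind}. Let $|\theta'-\theta|\le\delta_{i+1}$, and put $\rho=\delta_i-\delta_{i+1}$ and $\theta''=\theta'\pm\rho$. For the polymer with tilt $\theta'$ ending at $(0,j)$, and for $j'<j$,
$$\log Q(X_{j'}=y)=H_{j'}^{\theta'}(y)+\log Z(y,j'+1;0,j)-H_j^{\theta'}(0).$$
Bound the middle term by the flat profile with tilt $\theta''$ started from row $j'$. It is at most $-\theta''y+(j-j')\gamma(\theta'')+O_\prec(B_i)$. By hypothesis,
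$$|\gamma(\theta'')-\gamma(\theta')+s(\theta''-\theta')|\le\rho L/n .$$
Choosing the better sign in $\theta''$, we obtain for $|y|\le n^2$
\begin{equation}\label{decay}
\log Q(X_{j'}=y)\le-\rho\big(|y+s(j-j')|-L\big)+O_\prec(B_i).
\end{equation}
Larger $|y|$ are negligible by Lemma \ref{line}. So w.o.p.\ at least half of the mass lies on paths in the tube of half-width $T=L+n^\eps B_i/\delta$ around the line of direction $s$.

Restrict $H^{\theta'}_j(x)-\theta'x$ to such a tube, for $x=0$ and for $x=\lceil3T+C\rceil$. The two tubes are disjoint, so the two restricted variables are i.i.d. By Theorem \ref{incr} they differ by $O_\prec(\s T)$, where $\s T$ denotes $\sqrt T$. Hence each is within $O_\prec(\sqrt T)$ of their common median $\mu$, and $H_j^{\theta'}(0)=\mu+O_\prec(\sqrt T)$.

To locate $\mu$, apply part 2 of Lemma \ref{line} to $n$ blocks of $j$ rows, with $n^2$ in place of $n$. This gives $H^{\theta'}_{nj}(0)=n\mu+O_\prec(n\sqrt T)$. Part 1 of that lemma gives $H^{\theta'}_{nj}(0)=nj\gamma(\theta')+O_\prec(n)$. So $\mu=j\gamma(\theta')+O_\prec(\sqrt T)$. Since $1/\delta\le\sqrt L$, we have $\sqrt T\le2n^\eps B_{i+1}$. As $\eps$ is arbitrary, the induction is complete, and part 1 follows.

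We may now use \eqref{decay} with $\theta'=\theta$, $\rho=\delta/2$ and $\sqrt L$ in place of $B_i$. This gives part 2 for the flat boundary condition.

The random boundary condition reweights the flat polymer measure by $e^{V(X_0)}$, where $V$ is a centred random walk that we may take to vanish at $\lfloor x-sn\rfloor$. Discard the paths with $X_0<x-n^2$ by Lemma \ref{line}. On the remaining paths, for any $\eps'>0$, w.o.p.
$$|V(X_0)|\le n^{\eps'}\sqrt{D+1}\le\tfrac\delta4(D-L)_++Cn^{2\eps'}\sqrt L .$$
Under the flat measure $D\prec L$ on at least half of the mass, so the first bound shows that the normalizing constant is at least $\exp(-O_\prec(\sqrt L))$. By the second bound, the reweighted tail of $D-L$ still decays at rate $\delta/4$, up to a factor $\exp(O_\prec(\sqrt L))$. Part 2 follows.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pfmain}

Write $F(y,x)=\log Z(y,1;x,n)$, $F=F(0,m)$ and $G(k)=n\Lambda(s+k/n)$. The function $k\mapsto n\Phi_s(k/n)/\sqrt k$ is continuous and non-decreasing. So $2G(0)-G(\ell)-G(-\ell)\le\sqrt\ell$, with equality unless $\ell=sn/2$.

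\medskip
\emph{Step 1: the lower bound on $\ell$.} Let $\ell'=\max(\ell,n^{1/4})$ and
$$\theta=\frac{G(\ell')-G(-\ell')}{2\ell'} .$$
This tilt lies in a compact subset of $(0,\infty)$. If $\ell<sn/2$, the slopes of the chords of $G$ over $[-\ell',0]$ and $[0,\ell']$ lie on opposite sides of $\theta$, at distance at least $1/(2\sqrt{\ell'})$. So Proposition \ref{tube} applies with $\delta=1/(4\sqrt{\ell'})$ and $L=16\ell'$. If $\ell=sn/2$, it applies with $\delta=n^{-1/2}$ and $L=Cn$.

In both cases, for the flat boundary condition, $\Var H_n^\theta(0)\le n^\eps\ell'$. Moreover the polymer is concentrated in a set $\mathcal T$ of at most $n^{1+\eps}\ell'$ sites.

We compare this with the lower bound of Wehr and Aizenman \cite{WA}. For a site $z$ let $g_z(t)=\E[H^\theta_n(0)\mid\omega_z=t]$. Then $g_z'(t)=\E[Q^\theta(z\in\pi)\mid\omega_z=t]$, which is within a factor $e^{|t|}$ of $g_z'(0)$. By orthogonality,
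$$\Var H_n^\theta(0)\ge\sum_z\Var g_z(\omega_z)\ge c\sum_{z\in\mathcal T}g_z'(0)^2 .$$
For a large constant $M$, a union bound shows that w.o.p.\ every path from row $1$ to $(0,n)$ has $|\omega_z|\le M$ on at least half of its sites. Hence $e^M\sum_{z\in\mathcal T}g_z'(0)\ge n/4$. By the Cauchy--Schwarz inequality, $n^\eps\ell'\ge cn^{1-\eps}/\ell'$. So $\ell=\ell'\ge n^{1/2-o(1)}$.

\medskip
\emph{Step 2: two auxiliary tilts.} The concave function $\widetilde G(k)=G(k)-G(0)-\theta k$ vanishes at $0$ and satisfies $\widetilde G(\ell)=\widetilde G(-\ell)\ge-\sqrt\ell/2$. Hence
\begin{equation}\label{dual}
0\le n\gamma(\theta)+\theta sn-n\Lambda(s)=\max\widetilde G\le\sqrt\ell/2 ,
\end{equation}
and the slopes of $\widetilde G$ on $[-\ell/2,\ell/2]$ are at most $3/(2\sqrt\ell)$ in absolute value. So any direction of a tilt $\theta'\ge\theta+2/\sqrt\ell$ has the form $s-d'/n$ with $\ell/2\le d'\le Cn$.

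Fix a small $\eps$. Divide $[\theta+2/\sqrt\ell,\ \theta+n^\eps/\sqrt\ell]$ into $\lceil C\log n\rceil$ equal intervals. Since $d'$ is monotone in $\theta'$, one of these intervals has the following property: there is a $d\ge\ell/2$ such that $d'\in[d,1.1d]$ throughout its interior. Let $\theta_+$ be its midpoint.

Proposition \ref{tube} applies at $\theta_+$ with direction $s-d/n$, with $L=d/10$, and with $\delta=n^{\eps/2}/\sqrt\ell$. It shows that w.o.p.\ at least half of the mass of the $\theta_+$ polymer ending at $(x,n)$ is on paths that stay within $d/8$ of the segment from $(x-sn+d,0)$ to $(x,n)$. In particular, if $|x-m|\le\ell/8$, these paths start to the right of $\ell/8$. In the same way we find $\theta_-\in[\theta-n^\eps/\sqrt\ell,\theta]$ for which the corresponding paths start to the left of $-\ell/8$.

Let $H^\pm$ be the profile on row $n$ with tilt $\theta_\pm$ and the random boundary condition. By \eqref{cross}, $F(y,x')-F(y,x)$ is non-decreasing in $y$ when $x\le x'$. So w.o.p., for $|y|\le\ell/8$ and $y\le x\le x'$,
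\begin{align}
F(y,x')-F(y,x)&\le H^+(x')-H^+(x)+\log2&&\text{if }|x-m|\le\ell/8,\label{up}\\
F(y,x')-F(y,x)&\ge H^-(x')-H^-(x)-\log2&&\text{if }|x'-m|\le\ell/8.\label{down}
\end{align}

\medskip
\emph{Step 3: upper bounds.} For the flat boundary condition, Step 1 and \eqref{dual} give
$$F\le H_n^\theta(m)=n\Lambda(s)+O_\prec(\sqrt\ell).$$
Rotating the lattice by a half turn carries $W_n(0)$ to $\sum_xe^{F(0,x)-\theta x}$. So by Proposition \ref{tube} there is a random $x^*$ with
$$|x^*-m|\prec\ell,\qquad F(0,x^*)\ge\theta x^*+n\gamma(\theta)-O_\prec(\sqrt\ell).$$
Use \eqref{up} if $x^*\ge m$ and \eqref{down} otherwise. Together with Theorem \ref{incr}, this gives
$$F(0,x^*)-F\le\theta(x^*-m)+O_\prec(n^\eps\sqrt\ell).$$
Since $\eps$ is arbitrary, we conclude from \eqref{dual} that $F=n\Lambda(s)+O_\prec(\sqrt\ell)$.

For any set of paths, its $Q_{m,n}$ probability is at most $\exp(H^\theta_n(m)-F)=\exp(O_\prec(\sqrt\ell))$ times its probability under the flat measure $Q^\theta$. So Proposition \ref{tube} gives the stated bound on $D$. This proves all the upper bounds in the theorem.

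\medskip
\emph{Step 4: the lower bound on the variance.} For $1\le k\le\ell/8$ write
$$F(k,m+k)-F(0,m)=B-B',$$
where $B=F(k,m+k)-F(k,m)$ and $B'=F(0,m)-F(k,m)$. The half turn $(i,j)\mapsto(m+k-i,\,n+1-j)$ carries $B$ to $B'$.

Take $k=\lfloor n^{-4\eps}\ell\rfloor$ and put $B^\pm=H^\pm(m+k)-H^\pm(m)$. By \eqref{up} and \eqref{down}, w.o.p.\ the variable $\Gamma=B^+-B^-+2\log2$ is non-negative and $|B-B^+|\le\Gamma+1$. Its mean is
$$(\theta_+-\theta_-)k+2\log2\le Cn^{-\eps}\sqrt k,$$
and $\Gamma\prec\sqrt k$ by Theorem \ref{incr}. Hence $\E(B-B^+)^2=o(k)$. On the other hand, $\Var B^+\ge ck$ by part 3 of that theorem.

Define $\bar B$ like $B^+$, but using only the paths that stay within $d/7$ of the segment from $(d,0)$ to $(m,n)$. By Step 2, w.o.p.\ $|\bar B-B^+|\le\log2$. The variable $\bar B$ depends only on row $0$ and on the weights in this tube.

The half turn produces a variable $\bar B'$ with $\E(B'-\bar B')^2=o(k)$. It depends only on row $n+1$ and on the rotated tube. The two tubes are parallel, and their centre lines are at horizontal distance $d-k+O(1)$. So they are disjoint, and $\bar B,\bar B'$ are independent. Therefore, for large $n$,
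$$4\Var F\ge\Var(B-B')\ge\tfrac12\Var(\bar B-\bar B')-o(k)\ge ck/4 .$$
Thus $\Var F\ge\ell n^{-o(1)}$.

\medskip
\emph{Step 5: the lower bound on $D$.} Let $\bar D=\E\int D\,dQ_{m,n}$, $r=n^{-5\eps}\ell$ and $k=\lceil3r\rceil$. By \eqref{up}, \eqref{down} and Theorem \ref{incr}, both $B$ and $B'$ equal $\theta k+O_\prec(\sqrt r)$ for this $k$. So $\E(B-B')^2\le n^\eps r$.

Let $F^*$ be the free energy of the paths with $D\le r$, truncated to the interval $n\Lambda(s)\pm n^\eps\sqrt\ell$. Markov's inequality gives $\P(Q_{m,n}(D>r)>1/2)\le2\bar D/r$. With Step 3, this yields
$$\E(F-F^*)^2\le C+Cn^{2\eps}\ell\bar D/r .$$
The variable $F^*$ is independent of its translate by $k$. Hence
$$n^{-\eps}\ell\le\Var F\le C\big(n^\eps r+n^{2\eps}\ell\bar D/r\big).$$
It follows that $\bar D\ge cn^{-8\eps}\ell$, which completes the proof of Theorem \ref{main}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
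Put $u_n=\ell_n(s)/n$. Whenever $u_n<s/2$, we have $\Phi_s(u_n)=\sqrt{u_n/n}$. If $\Phi_s(u)=u^{\kappa+o(1)}$, this gives $u_n=n^{-1/(2\kappa-1)+o(1)}$, that is, $\ell_n(s)=n^{2\chi+o(1)}$. Conversely, this behaviour of $u_n$ gives $\Phi_s(u_n)=u_n^{\kappa+o(1)}$. The estimate extends to all small $u$ because $\Phi_s$ is monotone and $\log u_{n+1}/\log u_n\to1$. Part 1 now follows from Theorem \ref{main}.

For part 2, the bound $\ell_n(s)\ge n^{1/2-\eps}$ gives $\Phi_s(n^{-1/2-\eps})\le n^{-3/4}$. So $\Phi_s(u)\le u^{3/2-o(1)}$, locally uniformly in $s$. By concavity, the slopes of $\Lambda$ on $[s-u/2,s+u/2]$ differ by at most $3\Phi_s(u)/u$, and the claim follows.
\end{proof}

\end{document}
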